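\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Total Curvature of Shortest Paths on Convex Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a shortest path on the boundary of a convex body of $\R^d$ has total curvature at most $(C\sqrt d)^d$, where $C$ is an absolute constant. For $d=3$, a universal bound was conjectured by Agarwal, Har-Peled, Sharir and Varadarajan, and proved by Lebedeva and Petrunin. To our knowledge, no such bound was known in any higher dimension. On the middle third of the path, our bound does not even depend on $d$. The proof uses offsets and Lipschitz test functions, as does the stability theory of curvature measures. It follows that the curvature measure of a shortest path is H\"older stable, uniformly over all convex bodies.
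\end{abstract}

\noindent\textbf{Key-words:} total curvature, shortest path, convex hypersurface, offset, curvature measure

\section{Introduction}

\paragraph{Motivation.}
A shortest path on the boundary of a convex body is straight when seen from within the boundary, but it bends in the ambient space. The amount of bending is its \emph{total curvature}. On a polytope, the path is a polygonal line and its total curvature is the sum of its exterior angles. This scale invariant quantity controls the number of segments needed to approximate the path. In their work on approximate shortest paths, Agarwal, Har-Peled, Sharir and Varadarajan \cite{AHSV} conjectured that it is bounded by a universal constant for convex polytopes of $\R^3$. We consider the same question in $\R^d$: is there a bound that depends on the dimension alone?

There are two obstacles. The first is that the differential equation of geodesics is not enough, since a geodesic that does not minimize length can wind around the body forever. The second is that the body may be thin in several directions, at unrelated scales. Already in $\R^3$, a shortest path can spiral around a thin body any number of times \cite{BKZ}. One can therefore neither confine the normals along the path to a small cap, nor rely on a large ball inside the body.

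\paragraph{Related previous works.}
Liberman's lemma \cite{Liberman} implies that a geodesic on a convex surface has locally finite total curvature. Usov \cite{Usov} found the optimal bound on the graph of a convex function, in terms of its Lipschitz constant. The question of a universal bound for shortest paths was also raised by Pach \cite{Pach}. B\'ar\'any, Kuperberg and Zamfirescu \cite{BKZ} gave a bound in terms of the ratio of the circumradius to the inradius, and showed that the total curvature can exceed $2\pi$. Closest to our work is the paper of Lebedeva and Petrunin \cite{LP}, which proves the conjecture for all convex surfaces of $\R^3$. Their argument is three-dimensional, and as far as we know the question has remained open for every $d\geq4$.

Similar tools appear in another problem. Chazal, Cohen-Steiner, Lieutier and Thibert \cite{CCLT} proved that the curvature measures of offsets are stable under Hausdorff perturbations. They first replace the set by an offset with a $C^{1,1}$ boundary. They then test the curvature against Lipschitz functions, so that Stokes' formula leaves only positions and directions. Finally, they bound the deviation of directions by the square root of the deviation of positions. Estimates of this kind need an a priori bound on the mass of the curvature. In \cite{CCLT} it comes from the reach, and in the recent work \cite{CSC} it is a hypothesis.

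We borrow a device from the theory of self-contracted curves \cite{MP,DDDL}. Vectors that make pairwise nonobtuse angles lie in a cone of bounded aperture, and the axis of this cone can be taken in a fixed finite set.

\paragraph{Contributions.}
We answer the question positively in every dimension (Theorem~\ref{thm:main}), and we obtain a bound independent of the dimension away from the endpoints (Theorem~\ref{thm:middle}). The proof does not use \cite{LP}.

Three steps of our proof loosely resemble those of \cite{CCLT}. They are Section~\ref{sec:limit}, Lemma~\ref{lem:test} and Lemma~\ref{lem:two}. The constants in \cite{CCLT} depend on the reach and blow up when the offset parameter tends to $0$. The main new observation is that minimality can take the place of the reach: a shortest path that stays close to two non-parallel supporting hyperplanes is almost straight. As a result, the normals that escape the test function lie in only two small caps, where Liberman's argument applies.

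\paragraph{Outline.}
Sections~\ref{sec:convex} and~\ref{sec:curv} recall what we need on convex hypersurfaces and on the curvature of paths. The results are stated in Section~\ref{sec:results}. Section~\ref{sec:offset} collects properties of shortest paths on an offset. Section~\ref{sec:interior} bounds the curvature away from the endpoints, and Section~\ref{sec:end} deals with the endpoints. Section~\ref{sec:limit} combines the two estimates and removes the offset.

\section{Definitions and background on convex hypersurfaces}\label{sec:convex}

Throughout, $d\geq2$. A \emph{convex body} is a compact convex subset $K$ of $\R^d$ with nonempty interior.

\subsection{Projection and offsets}
The nearest point projection $p_K$ onto $K$ is $1$-Lipschitz, and it maps $\R^d\setminus\operatorname{int}K$ into $\partial K$ \cite[Section 1.2]{Schneider}. We call $K$ \emph{regular} if $\partial K$ is a $C^1$ hypersurface whose outer unit normal is Lipschitz. For $r>0$, the \emph{offset} $K_r$ is the set of points within distance $r$ of $K$. It is a regular convex body, with normal $(x-p_K(x))/r$ at $x\in\partial K_r$ \cite[Theorem 4.8]{Federer}.

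\subsection{Shortest paths}
A \emph{shortest path} on $\partial K$ is a path of least length among the paths on $\partial K$ with the same endpoints. Unless otherwise stated, it is parametrized by arc length.

With its length metric, $\partial K$ has nonnegative curvature in the sense of Alexandrov (see \cite{AKP}), so its shortest paths do not branch \cite[Section 10.1]{BBI}. We use this classical fact in the following form, which is obvious for $d=2$. \emph{If $\gamma:[0,L]\to\partial K$ is a shortest path and $0<a<b<L$, then $\gamma|_{[a,b]}$ is the only shortest path from $\gamma(a)$ to $\gamma(b)$.}

\section{Definitions and background on the curvature of paths}\label{sec:curv}

The \emph{total curvature} $\Phi(\gamma)$ of a simple path $\gamma$ is the supremum, over the polygonal lines inscribed in $\gamma$, of the sum of their exterior angles. We need three standard properties, which can be found in \cite{Sullivan}.
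\begin{itemize}
\item $\Phi$ is lower semicontinuous under uniform convergence.
\item If $\gamma$ has unit speed and $\gamma'$ is Lipschitz, then $\Phi(\gamma)=\int|\gamma''|$.
\item If $\gamma$ has unit speed, then the total variation of $\gamma'$ is at most $\Phi(\gamma)$.
\end{itemize}
When $\Phi(\gamma)$ is finite, $\gamma''$ is thus a vector measure, the \emph{curvature measure} of $\gamma$. Its value on a Lipschitz function $f:[0,L]\to\R^d$ that vanishes at $0$ and $L$ is
\[
\mathcal C_\gamma(f)=-\int_0^L\ip{f'}{\gamma'}\,dt .
\]

\section{Main results}\label{sec:results}

\subsection{Bounds on the total curvature}

\begin{theorem}\label{thm:main}
There is an absolute constant $C\geq 1$ such that, for every convex body $K$ of $\R^d$ and every shortest path $\gamma$ on $\partial K$,
\[
\Phi(\gamma)\leq\Lambda_d:=(C\sqrt d)^d .
\]
\end{theorem}

\begin{theorem}\label{thm:middle}
If $\gamma:[0,L]\to\partial K$ is a shortest path on the boundary of a convex body of any dimension, then $\Phi(\gamma|_{[L/3,2L/3]})\leq2\cdot10^7$.
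\end{theorem}

The proofs occupy Sections~\ref{sec:offset} to~\ref{sec:limit}. We have not tried to optimize the constants.

\subsection{Approximation and stability}

The constants in the next statement do not depend on the shape of the bodies.

\begin{corollary}
Let $\gamma:[0,L]\to\partial K$ be a shortest path on the boundary of a convex body of $\R^d$, and let $0<\epsilon\leq1$.
\begin{enumerate}
\item Some inscribed polygonal line with at most $4\sqrt{\Lambda_d/\epsilon}$ edges is within Hausdorff distance $\epsilon L$ of $\gamma$.
\item Let $\tilde\gamma:[0,L]\to\partial\tilde K$ be a shortest path on the boundary of another convex body, with $|\gamma-\tilde\gamma|\leq\epsilon L$. For every Lipschitz $f$ vanishing at $0$ and $L$,
\[
|\mathcal C_\gamma(f)-\mathcal C_{\tilde\gamma}(f)|\leq6L\operatorname{Lip}(f)\sqrt{\Lambda_d\,\epsilon}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
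Let $m=\lceil\sqrt{\Lambda_d/\epsilon}\,\rceil\leq2\sqrt{\Lambda_d/\epsilon}$. We can cut $[0,L]$ into at most $2m$ intervals of length at most $L/m$, in the interior of which the variation of $\gamma'$ is at most $\Lambda_d/m$. On each of them, $\gamma$ is within $L\Lambda_d/m^2\leq\epsilon L$ of its affinely parametrized chord. This proves the first claim.

For the second, put $y=\gamma-\tilde\gamma$ and cut $[0,L]$ into $m$ equal intervals. On each of them, $|y'|$ is at most the norm of its mean plus its variation. Hence
\[
\int_0^L|y'|\leq2m\epsilon L+2\Lambda_dL/m\leq6L\sqrt{\Lambda_d\,\epsilon}.\qedhere
\]
\end{proof}

\section{About shortest paths on an offset}\label{sec:offset}

In Sections~\ref{sec:offset} to~\ref{sec:end}, $K$ is a regular convex body and $\gamma:[0,L]\to\partial K$ is a shortest path. We write $v=\gamma'$, and $n(t)$ for the outer unit normal at $\gamma(t)$. Thus $n$ is Lipschitz and $\ip vn=0$. The \emph{depth} of a point $x$ at time $t$ is
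\[
D_t(x)=\ip{n(t)}{\gamma(t)-x}.
\]
It is affine in $x$ and nonnegative on $K$. A point with $D_t(x)\leq0$ for some $t$ does not belong to $\operatorname{int}K$.

For $[a,b]\subset[0,L]$, we denote the mean velocity, the chord and the excess by
\[
\bar v=\frac{\gamma(b)-\gamma(a)}{b-a},\qquad
\lambda(t)=\gamma(a)+(t-a)\bar v,\qquad
E(a,b)=\int_a^b|v-\bar v|^2 .
\]
Note that $E(a,b)=(b-a)(1-|\bar v|^2)$.

\begin{lemma}\label{lem:min}
\begin{enumerate}
\item If $c:[a,b]\to\R^d$ is Lipschitz, vanishes at $a$ and $b$, and $\lambda+c$ avoids $\operatorname{int}K$, then $E(a,b)\leq\int_a^b|c'|^2$.
\item The velocity $v$ is Lipschitz, and $v'=-\kappa n$ for a bounded function $\kappa\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma:[a,b]\to\R^d\setminus\operatorname{int}K$ be a Lipschitz path from $\gamma(a)$ to $\gamma(b)$. The path $p_K\circ\sigma$ lies on $\partial K$ and is not longer than $\sigma$. So $\sigma$ has length at least $b-a$, and the Cauchy--Schwarz inequality gives
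\begin{equation}\label{eq:energy}
\int_a^b|\sigma'|^2\geq b-a .
\end{equation}
For $\sigma=\lambda+c$, the left side equals $(b-a)|\bar v|^2+\int|c'|^2$. This is the first claim.

Let now $\varphi$ be a Lipschitz vector field on $[0,L]$ that vanishes at the endpoints and satisfies $\ip\varphi n\geq0$. For $\epsilon>0$, the path $\gamma+\epsilon\varphi$ avoids $\operatorname{int}K$, so \eqref{eq:energy} yields $\int\ip v{\varphi'}\geq0$. Put $\kappa=\ip v{n'}$. Taking $\varphi=fn$ with $f\geq0$ shows that $\kappa\geq0$. Taking $\varphi=\pm(\psi-\ip\psi nn)$, with $\psi$ smooth and compactly supported, gives $\int\ip v{\psi'}=\int\kappa\ip\psi n$. This is the second claim.
\end{proof}

For a measurable set $S$ and an interval $I$, we write
\[
\kappa(S)=\int_S\kappa\,dt,\qquad\omega(I)=\sup_{s,t\in I}|v(s)-v(t)|\leq2 .
\]
In particular, $\Phi(\gamma)=\kappa([0,L])$ is finite.

Consider the shear $(x,v)\mapsto(x+\tau v,v)$, which also appears in \cite{CCLT}. Applied to $(\gamma(t),v(t))$ with $\tau=s-t$, it produces an involute of $\gamma$. We compare this involute with $\gamma(s)$ by setting
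\[
R_s(t)=\gamma(s)-\gamma(t)-(s-t)v(t),\qquad s,t\in[0,L].
\]
We have
\begin{equation}\label{eq:depth}
\ip{-n(t)}{R_s(t)}=D_t(\gamma(s))\geq0 .
\end{equation}

\begin{lemma}\label{lem:involute}
For every $s$ and almost every $t$,
\[
\frac12\,\frac{d}{dt}|R_s(t)|^2=(t-s)\,\kappa(t)\,D_t(\gamma(s)).
\]
In particular, $|R_s|$ is nonincreasing on $[0,s]$ and nondecreasing on $[s,L]$.
\end{lemma}

\begin{proof}
We have $R_s'(t)=-(s-t)v'(t)=(s-t)\kappa(t)n(t)$, and we apply \eqref{eq:depth}.
\end{proof}

\section{The curvature away from the endpoints}\label{sec:interior}

Here we bound the curvature on an interval $I$ by the oscillation of the velocity on $3I$, the interval with the same center and three times the length.

\begin{proposition}\label{prop:interior}
If $3I\subset[0,L]$, then $\kappa(I)\leq C_0\,\omega(3I)$, where $C_0=10^7$.
\end{proposition}

Both sides are invariant under homotheties of $K$. After also shifting the parameter, we assume in this section that $I=[-1,1]$ and $3I=[-3,3]$. We measure depths at the point
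\[
o=\frac12\int_2^3\big(\gamma(\rho)+\gamma(-\rho)\big)\,d\rho\ \in K .
\]
We need four lemmas. The first tests the curvature measure against the Lipschitz field $o-\gamma(t)$.

\begin{lemma}\label{lem:test}
$\displaystyle\int_I\kappa(t)D_t(o)\,dt\leq7\,\omega(I)\,\omega(3I)$.
\end{lemma}

\begin{proof}
Put $w=v(0)$, $u=v-w$ and $Y(t)=o-\gamma(t)+tw$, so that $Y'=-u$. Since $\ip{v'}v=0$, we have $-\ip{v'}w=\ip{u'}u$. Therefore
\[
\kappa D_t(o)=\ip{v'}{o-\gamma(t)}=\ip{u'}Y+t\ip{u'}u .
\]
An integration by parts gives
\[
\int_I\kappa D_t(o)\,dt=\Big[\ip uY+\frac t2|u|^2\Big]_{-1}^1+\frac12\int_I|u|^2
\leq2\,\omega(I)\sup_I|Y|+2\,\omega(I)^2 .
\]
Finally, for $t\in I$,
\[
Y(t)=\frac12\int_2^3\Big(\int_t^\rho u+\int_t^{-\rho}u\Big)d\rho ,
\]
so that $|Y(t)|\leq\frac52\,\omega(3I)$.
\end{proof}

\begin{lemma}\label{lem:sup}
$\omega(I)\leq16\sqrt{E(-2,2)}$.
\end{lemma}

\begin{proof}
Let $E=E(-2,2)$ and let $\bar v$ be the mean of $v$ on $[-2,2]$. For $t\in[-2,2]$,
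\[
\big|R_2(t)+(2-t)(v(t)-\bar v)\big|=\Big|\int_t^2(v-\bar v)\Big|\leq2\sqrt E .
\]
Some $t_0\in[-2,-1]$ satisfies $|v(t_0)-\bar v|\leq\sqrt E$, and then $|R_2(t_0)|\leq6\sqrt E$. By Lemma~\ref{lem:involute}, $|R_2(t)|\leq6\sqrt E$ for every $t\in I$. Since $2-t\geq1$ on $I$, we get $|v(t)-\bar v|\leq8\sqrt E$.
\end{proof}

The next lemma is where we use that $\gamma$ is a shortest path, and not merely a geodesic. Its proof first gives an estimate of square root type, which then improves itself to a linear one.

\begin{lemma}\label{lem:two}
Let $h>0$, and let $t_1,t_2\in I$ satisfy $D_{t_1}(o)\leq h$ and $D_{t_2}(o)\leq h$. Suppose that the normals $n_i=n(t_i)$ satisfy $|n_1-n_2|\geq\frac15$ and $|n_1+n_2|\geq\frac15$. Then $\omega(I)\leq7.5\cdot10^5\,h$.
\end{lemma}

\begin{proof}
Put $H=8h$. The sum of the four nonnegative numbers $D_{t_i}(\gamma(\pm\rho))$ has integral $2D_{t_1}(o)+2D_{t_2}(o)\leq4h$ over $\rho\in[2,3]$. Hence the set $G$ of those $\rho\in[2,3]$ for which all four are at most $H$ has measure at least $\frac12$.

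Fix $\rho\in G$, take $[a,b]=[-\rho,\rho]$, and put
\[
M=\max\big(H,\ |v(a)-\bar v|,\ |v(b)-\bar v|\big),\qquad\theta=H/M\leq1 .
\]
Since depths are affine, the chord satisfies, for $t\in[a,b]$,
\begin{equation}\label{eq:chord}
\begin{aligned}
D_{t_i}(\lambda(t))&\leq H\qquad(i=1,2),\\
D_a(\lambda(t))&=(t-a)\ip{n(a)}{v(a)-\bar v}\leq(t-a)M,\\
D_b(\lambda(t))&=(b-t)\ip{n(b)}{\bar v-v(b)}\leq(b-t)M .
\end{aligned}
\end{equation}

We now push the chord out of $K$. Since $|n_1-n_2|\geq\frac15$, we can choose $m_a,m_b\in\{n_1,n_2\}$ with $|n(a)+m_a|\geq\frac1{10}$ and $|n(b)+m_b|\geq\frac1{10}$. Whether or not they are equal, $|m_a+m_b|\geq\frac15$. For unit vectors $p,q$ with $|p+q|\geq\frac1{10}$, the vector
\[
\xi(p,q)=\frac{2H\,(p+q)}{|p+q|^2}
\]
has scalar product $H$ with both $p$ and $q$, and has norm at most $20H$. Let $c$ be the piecewise affine function with the following nodes and values:
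\[
\begin{array}{c|ccccc}
t&a&a+\theta&0&b-\theta&b\\ \hline
c(t)&0&\xi(n(a),m_a)&\xi(m_a,m_b)&\xi(m_b,n(b))&0
\end{array}
\]
On the four successive intervals we have
\[
\ip c{n(a)}=(t-a)M,\qquad\ip c{m_a}=H,\qquad\ip c{m_b}=H,\qquad\ip c{n(b)}=(b-t)M .
\]
By \eqref{eq:chord}, each point of $\lambda+c$ has nonpositive depth at one of the times $a,t_1,t_2,b$. So $\lambda+c$ avoids $\operatorname{int}K$. The two middle intervals have length at least $1$, and Lemma~\ref{lem:min} gives
\[
E(-\rho,\rho)\leq2\,\frac{(20H)^2}\theta+2\,(40H)^2\leq AHM,\qquad A=4000 .
\]

Write $E(\rho)=E(-\rho,\rho)=2\rho-|\gamma(\rho)-\gamma(-\rho)|^2/(2\rho)$. Differentiating, we find
\[
E'(\rho)=|v(\rho)-\bar v|^2+|v(-\rho)-\bar v|^2\geq0 .
\]
We have thus shown that
\[
E(\rho)\leq AH\max\big(H,\sqrt{E'(\rho)}\big)\qquad\text{for }\rho\in G .
\]
Suppose that $E(2)>2A^2H^2$. Then $E>AH^2$ on $[2,3]$, so $E'/E^2\geq(AH)^{-2}$ on $G$. Integrating over $[2,3]$, we obtain $1/E(2)\geq\frac12(AH)^{-2}$, a contradiction. Hence $E(2)\leq2A^2H^2$, and Lemma~\ref{lem:sup} yields
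\[
\omega(I)\leq16\sqrt2\,AH\leq7.5\cdot10^5\,h.\qedhere
\]
\end{proof}

The last lemma is a variant of Liberman's lemma in which the normal may leave a cap and come back any number of times.

\begin{lemma}\label{lem:cap}
Let $e$ be a unit vector and $S=\{t\in I:\ |n(t)-e|\leq\frac15\}$. Then
\[
\frac{49}{50}\,\kappa(S)\leq\omega(I)+\frac15\,\kappa(I).
\]
\end{lemma}

\begin{proof}
The set $S$ is compact, and we may assume that it is not empty. Let $(a,b)$ be a component of $[\min S,\max S]\setminus S$, and let $\bar v$ be the mean of $v$ on it. The numbers
\[
\ip{n(a)}{v(a)-\bar v}=\frac{D_a(\gamma(b))}{b-a},\qquad
\ip{n(b)}{\bar v-v(b)}=\frac{D_b(\gamma(a))}{b-a}
\]
are nonnegative. Moreover,
\[
\bar v-v(a)=\int_a^b\frac{b-t}{b-a}\,v'\,dt,\qquad v(b)-\bar v=\int_a^b\frac{t-a}{b-a}\,v'\,dt ,
\]
so $|v(a)-\bar v|+|\bar v-v(b)|\leq\kappa([a,b])$. Since $a,b\in S$, it follows that
\[
\int_a^b\kappa\ip en=\ip e{v(a)-\bar v}+\ip e{\bar v-v(b)}\geq-\frac15\,\kappa([a,b]).
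\]
On $S$ we have $\ip en\geq\frac{49}{50}$. Adding the contributions of $S$ and of all the components gives
\[
\frac{49}{50}\,\kappa(S)-\frac15\,\kappa(I)\leq\int_{\min S}^{\max S}\kappa\ip en
=\ip e{v(\min S)-v(\max S)}\leq\omega(I).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interior}]
We may assume that $\omega(I)>0$. Put $h=\omega(I)/(8\cdot10^5)$ and $B=\{t\in I:\ D_t(o)\leq h\}$. By Lemma~\ref{lem:test},
\[
\kappa(I\setminus B)\leq\frac{7\,\omega(I)\,\omega(3I)}h=5.6\cdot10^6\,\omega(3I).
\]
If $B$ is not empty, pick $t_1\in B$ and put $e=n(t_1)$. Since $\omega(I)>7.5\cdot10^5h$, Lemma~\ref{lem:two} shows that, for every $t\in B$, the normal $n(t)$ is within $\frac15$ of $e$ or of $-e$. Lemma~\ref{lem:cap}, applied to $e$ and to $-e$, gives
\[
\kappa(B)\leq\frac{100}{49}\,\omega(I)+\frac{20}{49}\,\kappa(I).
\]
Therefore $\frac{29}{49}\,\kappa(I)\leq(5.6\cdot10^6+3)\,\omega(3I)$, which implies the proposition.
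\end{proof}

\section{The velocity near an endpoint}\label{sec:end}

Infinitely many applications of Proposition~\ref{prop:interior} are needed to reach an endpoint, so we must sum the oscillations over all scales. Put
\[
\ell_k=2^{-k}L,\qquad P_k=[\ell_{k+1},\ell_k]\qquad(k\geq0).
\]

\begin{proposition}\label{prop:end}
Let $0<\eta\leq1$ and $N=(17\sqrt{d+1}/\eta)^d$. Then
\[
\sum_{k\geq0}\omega(P_k)\leq12\,\eta\,\Phi(\gamma)+\frac{816\,N}\eta .
\]
\end{proposition}

We translate $K$ so that $\gamma(0)=0$, and for $t>0$ we put
\[
z(t)=\frac{\gamma(t)}t,\qquad u(t)=v(t)-z(t)=\frac{R_0(t)}t .
\]
Then $|z|\leq1$, $|u|\leq2$ and $z'=u/t$. We call a time $t$ \emph{steep} if $R_0(t)\neq0$ and $D_t(\gamma(0))\geq\eta\,|R_0(t)|$. Two lemmas will show that, at a steep time, all the later values of $z$ lie ahead of $z(t)$ in one of $N$ fixed directions.

\begin{lemma}\label{lem:cone}
For every $t$ there is a unit vector $e_0$ such that
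\[
\ip{e_0}{R_s(t)}\geq\frac{|R_s(t)|}{\sqrt{d+1}}\qquad\text{for all }s\in[t,L].
\]
\end{lemma}

\begin{proof}
Write $y(\tau)=R_\tau(t)$ and fix $s>t$. For $\tau\in[t,s]$, put $F(\tau)=y(\tau)+(s-\tau)y'(\tau)$. Then $y(s)-F(\tau)=R_s(\tau)$, so Lemma~\ref{lem:involute} gives $|y(s)-F(\tau)|\leq|R_s(t)|=|y(s)|$. Hence $\ip{F(\tau)}{y(s)}\geq0$. Since $y(t)=0$ and
\[
\frac d{d\tau}\,\frac{y(\tau)}{s-\tau}=\frac{F(\tau)}{(s-\tau)^2},
\]
we get $\ip{y(\tau)}{y(s)}\geq0$ for $t\leq\tau\leq s$.

Let $X$ be the closure of the set of unit vectors $y(s)/|y(s)|$, where $s>t$ and $y(s)\neq0$. If $X$ is empty, any $e_0$ will do. Otherwise, let $p$ be the point of the convex hull of $X$ closest to the origin. By Carath\'eodory's theorem, $p=\sum_{i=0}^d\alpha_ix_i$ is a convex combination of points of $X$. Their scalar products are nonnegative, so $|p|^2\geq\sum\alpha_i^2\geq1/(d+1)$. By the choice of $p$, we have $\ip px\geq|p|^2$ for all $x\in X$. We take $e_0=p/|p|$.
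\end{proof}

\begin{lemma}\label{lem:record}
There is a set $\mathcal E$ of at most $N$ vectors of norm at most $2$ with the following property. For every steep time $t$, some $e\in\mathcal E$ satisfies
\[
\ip e{z(s)-z(t)}\geq\frac\eta8\,|u(t)|\qquad\text{whenever }2t\leq s\leq L .
\]
\end{lemma}

\begin{proof}
Let $\delta=\eta/(4\sqrt{d+1})$, and let $\mathcal E$ be a maximal $\delta$-separated subset of the closed ball of radius $2$. Comparing volumes shows that it has at most $(1+4/\delta)^d\leq N$ elements.

Given a steep time $t$, take $e_0$ as in Lemma~\ref{lem:cone}, and choose $e\in\mathcal E$ within $\delta$ of $-n(t)+\frac\eta2e_0$. By \eqref{eq:depth}, for $s\geq t$,
\[
\ip e{R_s(t)}\geq\Big(\frac\eta{2\sqrt{d+1}}-\delta\Big)|R_s(t)|\geq0 .
\]
Since $t$ is steep, \eqref{eq:depth} also gives
\[
\ip e{u(t)}\geq\Big(\eta-\frac\eta2-\delta\Big)|u(t)|\geq\frac\eta4\,|u(t)| .
\]
The lemma now follows from the identity
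\[
z(s)-z(t)=\Big(1-\frac ts\Big)u(t)+\frac{R_s(t)}s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:end}]
Let $g=|R_0|$ and $g_k=g(\ell_k)$. The function $g$ is Lipschitz and vanishes at $0$, and it is nondecreasing by Lemma~\ref{lem:involute}. On $P_k$ we thus have $|u|\leq2g_k/\ell_k$. From $v=z+u$ and $z'=u/t$ we deduce
\[
\omega(P_k)\leq(2+\log2)\sup_{P_k}|u|\leq6\,g_k/\ell_k .
\]
Writing $g_k=\sum_{j\geq k}(g_j-g_{j+1})$ and using $\sum_{k\leq j}1/\ell_k\leq2/\ell_j$, we obtain
\begin{equation}\label{eq:abel}
\sum_{k\geq0}\omega(P_k)\leq12\sum_{j\geq0}\frac{g_j-g_{j+1}}{\ell_j}.
\end{equation}

By Lemma~\ref{lem:involute}, $g'(t)\leq\eta\,t\,\kappa(t)$ at almost every time that is not steep. Let $Q$ be the set of indices $j$ such that $P_j$ contains a steep time. For $j\in Q$, let $s_j$ be the last steep time in $P_j$. It exists because $g$ is nondecreasing and the steep times form a closed subset of $\{g>0\}$. Then
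\[
\frac{g_j-g_{j+1}}{\ell_j}\leq\frac{g(s_j)}{\ell_j}+\eta\,\kappa(P_j)\leq|u(s_j)|+\eta\,\kappa(P_j)\qquad(j\in Q).
\]
For $j\notin Q$, the left side is at most $\eta\,\kappa(P_j)$.

Split $Q$ into at most $2N$ classes, according to the parity of $j$ and to a vector $e\in\mathcal E$ that Lemma~\ref{lem:record} provides for $s_j$. If $i<j$ belong to the same class, then $s_i\geq2s_j$, and so
\[
\frac\eta8\,|u(s_j)|\leq\ip e{z(s_i)}-\ip e{z(s_j)} .
\]
We sum this over the pairs of consecutive indices of the class. The right side telescopes and $|\ip ez|\leq2$. The smallest index of the class contributes $|u|\leq2$. The sum of $|u(s_j)|$ over the class is therefore at most $32/\eta+2\leq34/\eta$. Hence
\[
\sum_{j\geq0}\frac{g_j-g_{j+1}}{\ell_j}\leq\frac{68\,N}\eta+\eta\,\Phi(\gamma),
\]
and we conclude by \eqref{eq:abel}.
\end{proof}

\section{From the offset to the convex body}\label{sec:limit}

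We now prove Theorems~\ref{thm:main} and~\ref{thm:middle}.

\paragraph{Regular bodies.}
Suppose first that $K$ is regular. Theorem~\ref{thm:middle} is then Proposition~\ref{prop:interior} with $I=[L/3,2L/3]$, since $\omega\leq2$.

For Theorem~\ref{thm:main}, let $k\geq1$ and cut $P_k$ into two equal intervals. For each of them, the tripled interval lies in $P_{k+1}\cup P_k\cup P_{k-1}$. By Proposition~\ref{prop:interior},
\[
\kappa(P_k)\leq2C_0\big(\omega(P_{k+1})+\omega(P_k)+\omega(P_{k-1})\big).
\]
Summing over $k\geq1$ gives $\kappa([0,L/2])\leq6C_0\sum_{k\geq0}\omega(P_k)$. We apply Proposition~\ref{prop:end}, and we do the same for the reversed path. This yields
\[
\Phi(\gamma)\leq144\,C_0\,\eta\,\Phi(\gamma)+12\,C_0\,\frac{816\,N}\eta .
\]
Choose $\eta=1/(288\,C_0)$, which is an absolute constant. Since $\Phi(\gamma)$ is finite, the first term on the right can be absorbed, and
\[
\Phi(\gamma)\leq\frac{68}{\eta^2}\Big(\frac{17\sqrt{d+1}}\eta\Big)^d\leq(C\sqrt d)^d
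\]
for a suitable absolute constant $C$.

\paragraph{General bodies.}
Let $K$ be any convex body and $\gamma:[0,L]\to\partial K$ a shortest path. We may assume that $K$ contains the ball of radius $r_0>0$ centered at the origin. For $r>0$, put $\beta_r=1+r/r_0$, so that $K\subset K_r\subset\beta_rK$. Fix $0<a<b<L$.

The path $\beta_r\gamma$ avoids $\operatorname{int}K_r$. Hence the path $t\mapsto p_{K_r}(\beta_r\gamma(t))$, $t\in[a,b]$, lies on $\partial K_r$. Its length is at most $\beta_r(b-a)$, and its endpoints tend to $\gamma(a)$ and $\gamma(b)$ as $r\to0$. Let $\gamma_r$ be a shortest path on $\partial K_r$ with the same endpoints, parametrized on $[a,b]$ with constant speed. This speed is at most $\beta_r$.

By the Arzel\`a--Ascoli theorem, $\gamma_r$ converges uniformly along some sequence $r\to0$. The limit is a $1$-Lipschitz path $[a,b]\to\partial K$ from $\gamma(a)$ to $\gamma(b)$. It is therefore a shortest path with unit speed, and by the uniqueness recalled in Section~\ref{sec:convex} it equals $\gamma|_{[a,b]}$.

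The offsets $K_r$ are regular, so both bounds hold for $\gamma_r$, with constants that do not depend on $r$. By lower semicontinuity of the total curvature, they hold for $\gamma|_{[a,b]}$. Letting $a\to0$ and $b\to L$, and using lower semicontinuity once more, we obtain them for $\gamma$. \qed

\section{Conclusion and future works}

In every dimension, the total curvature of a shortest path on a convex hypersurface is bounded independently of the hypersurface. The dimension enters the proof only near the two endpoints, through the finite set of directions in Lemma~\ref{lem:record}.

Two questions remain open to us. The first is how the optimal bound grows with $d$, and whether it grows at all. Section~\ref{sec:end} uses only the geodesic equation, so minimality may allow a better estimate there. The second concerns nonconvex sets. For boundaries of sets of reach $r$, and hence for the offsets of sets with positive $\mu$-reach studied in \cite{CCLT}, it is natural to ask for a bound of the form $C(d)(1+L/r)$. The supporting hyperplanes would have to be replaced by supporting balls.

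\end{document}
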